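# Triangle-free sets at Hamming distance three: a short, self-contained proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_3(n,3)$ be the largest size of a subset of $\mathbb F_3^n$ with no three points pairwise at Hamming distance $3$. Csajbók, Mukkamala and Nagy proved that $T_3(n,3)=\Omega(3^n\log\log n/\log n)$, using asymptotically optimal cap sets and quoting OpenAI's lower bound for multicolour Ramsey numbers. We give a short proof from first principles that needs neither, and that gives better constants. It also raises the Ramsey bound from $k^{(1/3-o(1))k}$ to $k^{(1/2-o(1))k}$.

## 1. Introduction

Logarithms are natural unless a base is shown. Call an edge-colouring *triangle-free* if it has no monochromatic triangle. Let $R_k(3)$ be the least $N$ for which $K_N$ has no triangle-free colouring with $k$ colours.

### Previous results

Let $M(m)$ be the largest size of a cap (a set containing no affine line) in $\mathbb F_3^m$, and let $\alpha=\lim_{m\to\infty}\frac1m\log_3M(m)$. The main theorem of Csajbók, Mukkamala and Nagy [2] is
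$$
T_3(n,3)\ge\Big(\frac{\alpha}{27}-o(1)\Big)\frac{\log\log n}{\log n}\,3^n,
$$
with $\alpha/9$ in place of $\alpha/27$ along an infinite sequence of $n$. Its deepest ingredient, which is quoted there without proof, is OpenAI's bound $R_k(3)\ge k^{(1/3-o(1))k}$ [5]. Steiner [6] adapted OpenAI's construction to odd cycles. I know of no other proof of the theorem of [2], and of no earlier improvement of either bound.

### New results

**Theorem 1.** *As $n\to\infty$,*
$$
T_3(n,3)\ge\Big(\frac1{27}-o(1)\Big)\frac{\log\log n}{\log n}\,3^n .
$$
*Along an infinite sequence of $n$, the constant $1/27$ can be replaced by $1/9$.*

Trivially $\alpha\le1$, so this contains both assertions of [2]. It is strictly stronger, since $\alpha<0.923$ by [3]. We prove the required Ramsey bound as well.

**Theorem 2.** *As $k\to\infty$, $R_k(3)\ge k^{(1/2-o(1))k}$.*

### What is simpler, and what is borrowed

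The proof in [2] classifies equilateral triangles by local type and brings in the growth rate of caps. It then covers a group by random translates of a nearly optimal cap, cuts the cover into equal pieces, and applies the theorem of [5] to each piece. In the present proof:

- The classification is replaced by a short observation about signs.
- All the steps involving caps are replaced by one explicit formula, (2) below.
- The Ramsey colouring is constructed directly on tuples of permutations, without recursion.

No outside theorem is used.

The quadratic map and the lexicographic labelling in Section 2 come from [2], and the paraboloid in (2) is a classical cap. The idea of colouring edges by means of palettes and a guessing game comes from [5]. The list-decoding step in Section 3 follows the hat-guessing strategy of Alon, Ben-Eliezer, Shangguan and Tamo [1].

The new observations are that the guesses may be *adaptive*, and that a small set of inputs to the game can be excluded at negligible cost. The standard halving algorithm (see [4]) then gives the exponent $1/2$. This gain is what allows an explicit cap to replace the optimal ones.

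## 2. Theorem 2 implies Theorem 1

Suppose $F(x)=B(x,x)$, where $B$ is a bilinear map between vector spaces over $\mathbb F_3$. Expanding gives
$$
F(x)+F(x+h)+F(x-h)=2F(h). \tag{1}
$$

**Lemma 3.** *Let $q$ be a power of $3$ with $q^3\le3^d$. If $K_N$ has a triangle-free colouring with $q^2$ colours, then $T_3(n,3)\ge3^{n-d-1}$ for every $n\le N^{3^d/q^2}$.*

*Proof.* Let $\varphi$ be the colouring, with vertex set $V$ and colour set $\mathbb F_{q^2}$. Let $W$ be an $\mathbb F_3$-vector space of size $3^d/q^2$ containing $\mathbb F_q$ as a subspace, and order $W$ arbitrarily. Put $G=\mathbb F_{q^2}\times W$, so that $|G|=3^d$.

*A labelling with no zero-sum triangle.* Given distinct words $u,v\in V^W$, let $j\in W$ be the first index at which they differ, and let $c=\varphi(u_jv_j)$. Since $c^{q+1}\in\mathbb F_q$, we may define
$$
\gamma_{uv}=(c,\;c^{q+1}+j)\in G. \tag{2}
$$
This label determines both $c$ and $j$.

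Take three distinct words, and the first index $j$ at which they do not all agree. If two of them agree at $j$, then the three labels are $g,g,g'$, where $g'$ comes from a later index. Their sum is $g'-g\ne0$.

Otherwise all three labels come from the index $j$, and their colours are not all equal. If these colours sum to zero, they are $c,c+h,c-h$ with $h\ne0$. By (1), the second coordinates of the labels then sum to $2h^{q+1}\neq0$. So no triangle has label sum zero.

*The triangle-free set.* Index the coordinates of $\mathbb F_3^n$ by $n$ distinct words of $V^W$, and define
$$
\sigma(x)=\sum_u x_u\in\mathbb F_3,\qquad F(x)=\sum_{\{u,v\}:\,u\ne v}x_ux_v\,\gamma_{uv}\in G.
$$
Some fibre of $(\sigma,F)$ has at least $3^{n-d-1}$ points. Suppose that it contains $x,y,z$ pairwise at distance $3$.

Each of $y-x$, $z-y$, $x-z$ has three nonzero entries with sum zero, so it equals $\pm\mathbf 1_S$ for some $3$-set $S$. Two of these differences have the same sign, say $\varepsilon\mathbf 1_S$ and $\varepsilon\mathbf 1_T$. The third is minus their sum and has support $S\cup T$, which forces $S=T$.

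Hence the three points are $x$ and $x\pm\mathbf 1_S$. Their $F$-values are equal, so they sum to zero, and (1) gives $F(\mathbf 1_S)=0$. But $F(\mathbf 1_S)$ is the label sum of the triangle $S$, a contradiction. ∎

*Proof of Theorem 1.* For $d\ge3$, take $q=3^{\lfloor d/3\rfloor}$, $N=R_{q^2}(3)-1$ and $n_d=N^{3^d/q^2}$. By Theorem 2,
$$
\log n_d\ge(1-o(1))\,3^d\log q=\big(\tfrac13-o(1)\big)\,3^d\log 3^d .
$$
The function $\lambda(n)=\log n/\log\log n$ is eventually increasing, so $\lambda(n_d)\ge(\frac13-o(1))3^d$. For $n=n_d$, Lemma 3 therefore gives a set of density at least $3^{-d-1}\ge(\frac19-o(1))/\lambda(n)$.

For general large $n$, take the least $d$ with $n\le n_d$. Then $\lambda(n)\ge\lambda(n_{d-1})\ge(\frac19-o(1))3^d$, and the density is at least $3^{-d-1}\ge(\frac1{27}-o(1))/\lambda(n)$. ∎

## 3. A guessing game

Let $H$ be a sufficiently large integer, and put
$$
[H]=\{0,\dots,H-1\},\qquad r=\lceil3\log_2H\rceil,\qquad t=Hr^5 .
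$$

A word $v\in[H]^t$ is hidden from a player and revealed over rounds $i=1,\dots,H-1$. At the start of round $i$, the player sees the positions of the symbols $0,\dots,i-1$ in $v$. The player may then bet on some positions, but **may never bet on the same position twice**. A bet on position $a$ in round $i$ is *correct* if $v_a=i$. A deterministic strategy *beats* $v$ if it makes at least one correct bet.

The next lemma concerns two players, each of whom knows one word and bets on the other's. Outside a small set of words, one of them always succeeds.

**Lemma 4.** *There are a set $X\subseteq[H]^t$, with $0\in X$ and $|X|\le(2r)^t$, and strategies $A_u,B_u$ for each $u\notin X$, with the following property. For all $u,v\notin X$, either $A_u$ beats $v$ or $B_v$ beats $u$.*

*Proof.* Split the $t$ positions into $s=Hr^3$ blocks of length $m=r^2$. Call a block of a word *rich* if it contains at least $r$ distinct nonzero symbols. Let $X$ consist of the words that have fewer than $s$ nonzero entries or have no rich block. Since $H^{1/r}\le2^{1/3}$,
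$$
|X|\le2^tH^s+(H^rr^m)^s=(2H^{1/m})^t+(rH^{1/r})^t\le(2r)^t .
$$

*Short lists.* Choose a uniformly random map $f:[H]^m\to\{1,\dots,H-1\}^s$. For $z\in\{1,\dots,H-1\}^s$, let $L(z)$ be the set of $w\in[H]^m$ for which $f(w)$ differs from $z$ in every position. For fixed $z$, the events $w\in L(z)$ are independent, and each has probability at most $e^{-s/H}=e^{-r^3}$. So the probability that some $L(z)$ has $s$ or more elements is at most
$$
H^s\,H^{ms}\,e^{-r^3s}=\big(H^{r^2+1}e^{-r^3}\big)^s<1 .
$$
Fix $f$ such that $|L(z)|<s$ for every $z$.

*The strategy $B_v$.* Let $w\in[H]^m$ be the first rich block of $v$. For $b=1,\dots,s$, bet on the $b$-th nonzero position of the hidden word $u$ in round $f(w)_b$. This is possible because the zeros are visible from the start. If $B_v$ does not beat $u$, then $w\in L(z)$, where $z$ lists the first $s$ nonzero entries of $u$.

*The strategy $A_u$.* The list $L(z)$ depends only on $u$. Play separately on each block of the hidden word $v$. The *candidates* for a block are the words of $L(z)$ consistent with everything revealed about that block so far. In round $i$, look for a position of the block, not yet bet on, at which more than half of the candidates have the symbol $i$. If there is one, bet on the first such position.

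Suppose that both strategies fail, and consider the first rich block of $v$. Its content $w$ is always a candidate. Call round $i$ *halving* if revealing the positions of the symbol $i$ removes at least half of the candidates. There are at most $\log_2s$ halving rounds.

Every round with a bet in this block is halving, because the bet is wrong. So at most $\log_2s$ positions of the block are ever bet on.

Now suppose that a symbol $i\ne0$ occurs in $w$ at a position that is never bet on. Then round $i$ is halving: either a bet was made in the block in that round, or at most half of the candidates had $i$ at this position.

Hence $w$ has at most $2\log_2s=2\log_2H+6\log_2r<r$ distinct nonzero symbols. This contradicts the richness of $w$. ∎

## 4. Proof of Theorem 2

We construct a triangle-free colouring whose colours are the $k=tH=H^2r^5$ pairs $(a,c)$ with $1\le a\le t$ and $c\in[H]$.

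**The vertices.** Let $x=(x_1,\dots,x_t)$ be a tuple of permutations of $[H]$. We regard $x_a(c)$ as the *time* that $x$ assigns to the colour $(a,c)$. The tuple $x$ acts bijectively on words $P\in[H]^t$ by
$$
x(P)=(x_1(P_1),\dots,x_t(P_t)).
$$
Its *palette at time $j$* is the word $x^{(j)}=x^{-1}(j,\dots,j)$. We write $x(P)-j$ for the result of subtracting $j$ from every entry of $x(P)$, modulo $H$.

Choose independent random sets $\mathcal P_0,\dots,\mathcal P_{H-1}\subseteq[H]^t$, each containing every word independently with probability $p=1/|X|$. Let $V$ be the set of tuples $x$ such that, for every $j\in[H]$,
$$
\{P\in\mathcal P_j:\ x(P)-j\in X\}=\{x^{(j)}\}. \tag{3}
$$
For fixed $x$ and $j$, exactly $|X|$ words $P$ satisfy $x(P)-j\in X$, and $x^{(j)}$ is one of them. So (3) has probability $p(1-p)^{|X|-1}\ge p/e$. By linearity of expectation, we can fix the sets $\mathcal P_j$ so that
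$$
|V|\ge(H!)^t\Big(\frac pe\Big)^H\ge e^{-H}\Big(\frac{H}{2er}\Big)^{k}=k^{(1/2-o(1))k}. \tag{4}
$$

**The colouring.** Given distinct $x,y\in V$, let $j$ be the first time at which their palettes differ. Write $P=x^{(j)}$ and $Q=y^{(j)}$, naming the vertices so that $P$ precedes $Q$ lexicographically. By (3), both $P$ and $Q$ lie in $\mathcal P_j$, and the words
$$
u=x(Q)-j,\qquad v=y(P)-j
$$
lie outside $X$. Since $x$ and $y$ share all their palettes before time $j$, every entry of $x(Q)$ and $y(P)$ is at least $j$. So these subtractions do not wrap around.

Let $x$ play $A_u$ against $v$, and let $y$ play $B_v$ against $u$. By Lemma 4, some bet is correct. Select one, say on position $a$, and call the vertex that made it the *winner* of the edge $xy$. Colour this edge $(a,P_a)$ if the winner is $x$, and $(a,Q_a)$ if the winner is $y$.

By construction, the winner assigns time $j$ to the colour of the edge. The other endpoint assigns it some time $i>j$, and the selected bet was made in round $i-j$.

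**There is no monochromatic triangle.** Suppose that all three edges on $x,y,z$ have colour $(a,c)$. The three vertices assign distinct times to this colour, so after renaming them we have
$$
j=x_a(c)\;<\;i=y_a(c)\;<\;i'=z_a(c).
$$
Then $x$ is the winner of both $xy$ and $xz$, and its palettes first differ from those of $y$ and of $z$ at time $j$. The winner of $yz$ is $y$, so $y$ and $z$ have the same palettes at all times before $i$.

In particular $y^{(j)}=z^{(j)}$, so $x$ uses the same strategy against $y$ as against $z$. Put $P=x^{(j)}$. The two hidden words $y(P)-j$ and $z(P)-j$ have each of the symbols $0,\dots,i-j-1$ in the same positions, since these positions are determined by $P$ and the shared palettes. So $x$ makes the same bets in round $i-j$ of the two games.

Against $y$, it bets on position $a$ in that round, and therefore it also does so against $z$. But against $z$ it bets on position $a$ in round $i'-j$ as well. This is impossible, since no position is bet on twice.

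Thus $R_k(3)>|V|$, and (4) proves Theorem 2 for $k=H^2r^5$. The ratio of consecutive such values of $k$ tends to $1$, and $R_k(3)$ is nondecreasing in $k$, so the bound holds for all $k\to\infty$. This completes the proofs of Theorems 2 and 1. ∎
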